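# The iteration complexity of Dikin's affine scaling algorithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the affine scaling algorithm for linear programming, with any of its standard step rules, needs exponentially many iterations on a family of programs of polynomial bit size. This holds even when it starts at the analytic center. We also prove that the same algorithm, from the same start, needs only polynomially many iterations if its steps are shortened by a polynomial factor. Both proofs rest on an exact discrete form of the correspondence between Hessian gradient flows and regularization paths.

## 1. The problem and the results

Consider the problem of minimizing $c\cdot v$, with $c\ne0$, over a bounded polytope with nonempty interior,
$$P=\{v: s_i(v)=a_i\cdot v-b_i\ge0,\ i=1,\dots,m\}.$$
At an interior point put $u_i=1/s_i$ and $H=\sum_i u_i^2a_ia_i^\top$. Write $\|h\|^2=h\cdot Hh$, and $\|\cdot\|_*$ for the dual norm. The *analytic center* is the point where $\sum_i u_ia_i=0$.

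An *affine scaling step* is
$$v^+=v-\tau H^{-1}c,\qquad \tau>0 .$$
Define $\delta$ by $s_i^+=(1-\delta_i)s_i$, so that $|\delta|_2=\tau\|c\|_*$. The standard rules choose $\tau$ so that $|\delta|_2=1$ (Dikin [D]), or $|\delta|_2=\lambda$ (short step [B]), or $\max_i\delta_i=\lambda$ (long step [VMF]). Here $\lambda\in(0,1)$ is fixed.

### Previous results

The method dates from 1967. Tseng and Luo [TL] proved asymptotic linear convergence of its iterates. Tsuchiya and Muramatsu [TM] proved that the long-step method converges to an optimum for $\lambda\le2/3$. For $\lambda=0.999$ it can fail from a specially chosen start [Ma].

The method has long been believed not to be polynomial; see [VL] and the introduction of [RS]. The main evidence is due to Megiddo and Shub [MS]. They showed that the *continuous* trajectories can pass near all vertices of a Klee–Minty cube when the starting point is pushed towards the boundary. This gives no bound for the discrete algorithm from a centered start.

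The known polynomial variants change the search direction or add centering steps [MAR, JRT, RS, BCJ]. To my knowledge, neither a superpolynomial lower bound nor a polynomial upper bound was known for the original iteration from a centered start.

### New results

**Theorem 1.** For all large $n$ there is an explicit linear program with $2n+3$ variables, a bounded feasible region and bit size $n^{O(1)}$, whose analytic center $v^0$ is rational of bit size $n^{O(1)}$, and which has the following property. Fix $\lambda<1$ and let $n\ge n_0(\lambda)$. If every step of an affine scaling sequence from $v^0$ satisfies
$$|\delta|_2\ge 1/n\qquad\text{and}\qquad \max_i\delta_i\le\lambda, \tag{1}$$
then after $2^n$ steps the objective still exceeds the optimum by at least $1/2$.

This covers the short-step and long-step rules for every $\lambda$, and every adaptive rule obeying (1). It also covers Dikin's rule. List each constraint twice: the center is unchanged, and a unit step becomes a step with $|\delta|_2=1/\sqrt2$ for the original list.

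**Theorem 2.** For any linear program as above and any $\epsilon\in(0,1)$, put $\Lambda=\ln(4m/\epsilon)$. Start at the analytic center and take steps with $|\delta|_2=1/(16m\Lambda)$. After $\lfloor128\,m^{3/2}\Lambda^2\rfloor$ steps, the optimality gap is at most $\epsilon$ times the initial gap.

Every linear program reduces to Karmarkar's canonical form [K], whose analytic center is the all-ones vector. Thus $O(m^{3/2}L^2)$ pure affine scaling steps suffice for programs of bit size $L$.

Both theorems count iterations in exact arithmetic. I have not optimized the exponents.

### The idea

Müller and Çaycı [MC] analyze entropy regularization in Markov decision processes through the *central path property*: the Hessian gradient flow of a linear objective is the path of Bregman-regularized optima. For earlier forms of this property see [AM, ABB].

Affine scaling is Euler's method for this flow with the logarithmic barrier. We show that the property survives discretization exactly, with an extra nonnegative cost on each slack. Theorem 2 keeps these costs small. Theorem 1 makes them grow in controlled proportions, so that they pin the iterates to an exponentially long path. Vanderbei [V] found a related trapping effect for a semi-infinite program.

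## 2. The discrete central path property

Put $y_i=u_i\delta_i/\tau=u_i^2\,a_i\cdot H^{-1}c$. Direct computation gives
$$\sum_i y_ia_i=c,\qquad u_i^+-u_i=\frac{\tau y_i}{1-\delta_i}=\tau y_i+\delta_i^2u_i^+ . \tag{2}$$
Let $t_j$ be the sum of $\tau$ over the first $j$ steps, and let $e^j_i\ge0$ be the sum of $\delta_i^2u_i^+$ over these steps. Summing (2) gives
$$\sum_i(u^j_i-e^j_i)a_i=\sum_iu_i^0a_i+t_jc. \tag{3}$$
Equivalently, if $D_\phi$ is the Bregman divergence of $\phi=-\sum_i\log s_i$, then
$$v^j=\arg\min_v\ \big\{t_j\,c\cdot v+e^j\cdot s(v)+D_\phi(v,v^0)\big\}.$$

**Proof of Theorem 2.** Let $\alpha=1/(16m\Lambda)$ and let $k$ be the stated number of steps, so that $k\alpha^2\le1/(2\sqrt m)$. Pairing (3) with $z-v^j$ for $z\in P$ gives
$$u^j\cdot s(z)+t_j\,c\cdot(v^j-z)\le m+e^j\cdot s(z). \tag{4}$$
Suppose $j\le k$ and $c\cdot z\le c\cdot v^j$. The objective decreases at every step, so for $l\le j$,
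$$(e^l-e^{l-1})\cdot s(z)\le\alpha^2u^l\cdot s(z)\le\alpha^2\big(m+e^l\cdot s(z)\big).$$
Hence $m+e^j\cdot s(z)\le m(1-\alpha^2)^{-j}\le m+\sqrt m$.

Take $z=v^j$. Then (3) gives
$$t_j\|c\|_*\le\big|(1-e_i^js_i(v^j))_i\big|_2\le2\sqrt m,$$
so $t_{j+1}\ge(1+\alpha/(2\sqrt m))\,t_j$. The unit ball of $\|\cdot\|$ around $v^0$ is feasible, so $t_1\ge\alpha/\mathrm{gap}_0$. Taking $z$ optimal in (4) now yields
$$\frac{\mathrm{gap}_k}{\mathrm{gap}_0}\le\frac{2m}{\alpha}\Big(1+\frac{\alpha}{2\sqrt m}\Big)^{-(k-1)}\le32m^2\Lambda e^{-3\Lambda}\le\epsilon.\qquad\blacksquare$$

## 3. Tools for the lower bound

From now on (1) holds, $n$ is large, $N=n^{16}$, and we consider only the first $2^n$ steps. Constants in $O(\cdot)$ and $\gtrsim$ depend only on $\lambda$. We write $a\sim b$ for $a=(1+o(1))b$.

A *run* is a set of consecutive steps, and its *time* is the sum of its $\tau$'s. The *energy* of a set of constraints is $\sum u_i$, and its *force* is $\sum y_ia_i$. The *impulse* of a constraint is $\tau y_i$. By (2),
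$$\tau y_i\le u_i^+-u_i\le\frac{\tau\max(y_i,0)}{1-\lambda},\qquad|\tau y_i|=u_i^2\,|\Delta s_i|. \tag{5}$$

We use the following classical consequence of the Cauchy–Binet formula [BT, VL].

**Lemma 3.** Let $A$ have full column rank and let $W$ be positive diagonal. Then $(A^\top WA)^{-1}A^\top W$ is a convex combination of the inverses of the nonsingular square row-submatrices of $A$, padded with zeros.

So a weighted least-squares solution is a convex combination of solutions of square subsystems. By transposition, if a set $I$ of constraints has force $f$, then $(y_i)_{i\in I}$ is a convex combination of basic solutions of $\sum_{i\in I}y_ia_i=f$. The weights do not depend on $f$.

**Lemma 4.** Let $X$ be a nondecreasing sequence with $|X|\le2^{2^{O(n)}}$, and let $0<\mu\le1$. At most $O(n+1/\mu)$ steps satisfy $\Delta X\ge\max(X^2,\mu)$.

*Proof.* At most one such step starts at $X\le-2$. At most $4/\mu+1$ start in $[-2,2]$. Each remaining one at least squares $X\ge 2$. ∎

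The size condition holds in all our applications. Indeed, the data are bounded by $2^{n^{O(1)}}$, and (1) gives $u_i\le2^{O(2^n)}$.

**Lemma 5.** Let $\kappa,U>0$ and $\theta\ge U/\kappa$. Suppose that throughout a run $|UX|\le 2^{2^{O(n)}}$,
$$\Delta X\ge\kappa\tau\max(|X|,1/U)^2,\qquad\tau\le2^{O(n)}(\theta+\text{time elapsed in the run}).$$
Then the run has time at most $2^{O(n^2)}\theta$.

*Proof.* By Lemma 4 applied to $UX$, only $O(n)$ steps have $\tau\ge\theta$. Each of them multiplies $\theta+\text{elapsed time}$ by at most $2^{O(n)}$. The other steps have total time at most $2^n\theta$. ∎

### Sliders

A *slider* of mesh $\omega$ in variables $(\zeta,p)$ consists of $N$ *pieces* and two *walls*:
$$\zeta-jp+\omega j(j+1)/2\ge0\quad(0\le j<N),\qquad p\ge0,\qquad N\omega-p\ge0.$$
Its *breakpoints* are $0,\omega,\dots,N\omega$. Piece $j$ has the smallest slack among the pieces when $p$ lies in the cell $[j\omega,(j+1)\omega]$. Its slack is always at least the distance from $p$ to that cell.

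Let $E$ be the energy of the pieces. Write the force of the slider as $(\ell,-F)$, where
$$\ell=\sum_jy_j,\qquad F=\sum_jjy_j-y_{\rm left}+y_{\rm right}.$$
By Lemma 3, $\sum_i|y_i|\le2(|F|+N|\ell|)$.

Let $\bar\jmath$ be the mean of $j$ with weights $u_j^2$, and put
$$w^{-2}=\sum_ju_j^2(j-\bar\jmath)^2+u_{\rm left}^2+u_{\rm right}^2.$$
The slider's quadratic form is $(\sum_j u_j^2)(h_\zeta-\bar\jmath h_p)^2+h_p^2/w^2$. Therefore
$$\Delta p=\tau(F-\bar\jmath\ell)w^2,\qquad\sum_{\rm slider}\delta_i^2=\frac{\tau^2\ell^2}{\sum_j u_j^2}+\tau^2(F-\bar\jmath\ell)^2w^2. \tag{6}$$

Let $\varrho$ be the distance from $p$ to the nearest breakpoint. A piece $l$ places from the current one has slack at least $l\varrho+l(l-1)\omega/2\ge l^2\varrho$. Replacing $\bar\jmath$ by the current index only increases the sum defining $w^{-2}$. Hence $w\ge\varrho/3$.

The slider is *pushed with strength $\Phi$* in a run if $F$ has constant sign, $|F|\sim\Phi$, and $|\ell|\le\Phi/N^2$.

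A *mover* in a run is a monotone quantity $X$ with a constant $\Phi'$, at most $N+1$ breakpoints, and a width $w$ at each step, such that
$$w\ge\tfrac13\operatorname{dist}(X,\text{breakpoints}),\qquad|\Delta X|\ge\tfrac12\tau\Phi'w^2.$$
Its *share* of a step is $\tau\Phi'w$. By (6), the coordinate $p$ of a pushed slider is a mover.

The next lemma shows that discretization errors multiply the energy of a slider as it is swept across. Put $G=2^{n^7}$.

**Lemma 6.** Suppose a slider is pushed with strength $\Phi$ in a run whose steps all start at $p\in[\omega/2,N\omega-\omega/2]$. Suppose its initial energy is $E_0\ge N^6/\omega$.

**(a)** At every iterate of the run, including the last, $E\ge E_0/2$, and the elapsed time $t$ satisfies $\Phi t\le3NE$.

**(b)** Suppose also that $p$ goes from at most $3\omega$ to more than $N\omega-\omega/2$. Suppose there are at most $n+1$ movers such that in every step one of them has share at least $n^{-3/2}/2$. Then the final energy is at least $GE_0$.

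*Proof.* (a) Since $p$ is monotone, (5) bounds the total absolute impulse of the walls by $8N/\omega$. Sum the lower bound in (5) with weights $j$ if $F>0$, or with weights $N-j$ if $F<0$. This gives
$$(1-o(1))\Phi t\le NE+8N/\omega.$$
Summing without weights gives $E\ge E_0-\Phi t/N^2$. These two inequalities imply (a).

(b) By (a), the current piece has slack at most $2\omega/N^5$, and all slacks of the slider are at most $N^2\omega$. By (1), the current piece had slack $o(\omega)$ one step earlier. So $p$ moves by less than $2\omega$ per step.

Cut the run at the first iterates with $p\ge5i\omega$, for $i=1,2,\dots$. This gives $N/5-O(1)$ segments between consecutive cuts. Consider one segment, with final energy $E'$.

*The segment takes time $\gtrsim E'/\Phi$.* Its final current piece has $u\le1/\omega$ at the start. It has $u\ge E'/3$ at the end, because all but two pieces have $u\le2/\omega$. The claim follows from (5) and $|y_i|\le3\Phi$.

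*Many segments contain a long step.* Let $J$ count the pairs (mover, nearest breakpoint) that occur in the segment. Fix one pair, with breakpoint $X_0$, and fix $\theta>0$. Consider the steps in which this pair occurs, the mover has share at least $n^{-3/2}/2$, and $\tau\in[\theta,2\theta)$. In these steps $X'=\pm\theta\Phi'(X-X_0)/18$ satisfies
$$\Delta X'\ge\max(X'^2,\,n^{-3}/576).$$
By Lemma 4 there are $O(n^3)$ such steps. Summing over dyadic $\theta$, the time of the segment is at most $O(n^3J)$ times its largest $\tau$.

By monotonicity, the values of $J$ over all segments sum to $O(nN)$. So $\gtrsim N$ segments have $J=O(n)$. Each of these contains a step with $\tau\Phi\gtrsim E'/n^4$.

*A long step creates energy.* At such a step let $j,j+1$ be the pieces that meet at the nearest interior breakpoint. Every other constraint of the slider has slack at least $\omega/2$, and hence impulse $O(N^2/\omega)$. Expanding $F-j\ell$ gives
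$$\tau y_{j+1}\ge\tau\Phi/2-O(N^4/\omega)\ge\tau\Phi/3.$$
The error term $\delta_{j+1}^2u_{j+1}^+$ in (2) is therefore at least $(\tau\Phi)^2/(9E)$.

The quantity $\tilde E=E+\Phi t/N^2$ lies in $[E,2E]$. In every step it grows by at least the sum of the error terms of the pieces. So it grows by a relative amount $\gtrsim n^{-8}$ in each of $\gtrsim N$ segments. Thus $\log\tilde E$ increases by $\gtrsim n^8$, which exceeds $\log(2G)$. ∎

## 4. The linear program

Besides $N=n^{16}$ and $G=2^{n^7}$, put
$$D=N^{10},\quad M=N^{60},\quad\Gamma=2^{n^3},\quad\xi=2^{-n^5},\quad\eta=2^{-n^6},$$
$$\varepsilon_k=8^{-k}\Gamma^{-2},\quad\varepsilon_*=\Gamma^{-4},\quad K_k=\Gamma^{11(n+1-k)},\quad(\chi_0,\dots,\chi_4)=(0,1,-\Gamma,1,0).$$
The variables are $z_0,\dots,z_n,\ p_1,\dots,p_n,\ r,\ q$. Write
$$d_k=2z_{k-1}-1,\qquad \zeta_k=z_k-d_k,\qquad \zeta_*=r-4z_n+2.$$
We minimize
$$z_0+\sum_{k=1}^n\varepsilon_kz_k+\varepsilon_*r+G^2(N-q)$$
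subject to the following constraints.

* **Gate $k$**, for $1\le k\le n$: two sliders of mesh $\eta$, in the variables $(z_k-\sigma d_k,\,p_k)$ for $\sigma=\pm1$. We call them *branches*. They share their two walls.
* **Clock:** the five pieces $r-jz_n+j(j+1)/10-\chi_j\sum_kK_kp_k\ge0$, for $0\le j\le4$.
* **Starter:** a slider of mesh $1$ in the variables $(2D-z_0,\,q)$.
* **Floor and ceilings:** $z_0\ge0$, $\zeta_k\le4$ and $\zeta_*\le4$.
* **Cap:** a redundant constraint, defined below.

Informally, the gates iterate the tent map and so define an exponentially long path. The starter drives the iterates from the center onto this path. The clock then sweeps the sliders of all gates back and forth, which supplies each gate with the energy it needs to stay tight.

### The center

In the coordinates $(z_0,q,\zeta,p)$ the feasible region satisfies $0\le z_0\le2D$, $0\le q\le N$, $0\le\zeta\le4$ and $0\le p_k\le N\eta$. Every term of the objective is nonnegative on it. Define the interior point $v^0$ by
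$$z_0=2D-N^{-6},\qquad q=\tfrac12,\qquad\zeta_k=\zeta_*=2,\qquad p_k=N\eta/2.$$

Split the constraints into three groups.

* $\mathcal A$ is the starter. It involves only $(z_0,q)$.
* $\mathcal B$ consists of the $+$ branches with their walls, clock piece $4$, and the ceilings. It involves only $(\zeta,p)$.
* $\mathcal C$ is everything else, including the cap.

For $R\ge1$, call a direction $h$ *$R$-bounded* if $|h_{z_0}|,|h_q|\le R$, $|h_\zeta|_\infty\le4$ and $|h_p|_\infty\le N\eta$. The identity
$$z_k=1+2^k(z_0-1)+\sum_{l\le k}2^{k-l}\zeta_l$$
shows that when $z_0\ge D$, each constraint of $\mathcal C$ other than the cap satisfies
$$s_i\ge1,\qquad|a_i\cdot h|/s_i=O(R/D)\quad\text{for all $R$-bounded }h. \tag{7}$$

Let $g=\sum_i a_i/s_i(v^0)$, summed over all constraints other than the cap. There are fewer than $N^2$ terms. Each term has product at most $N^{18}$ in absolute value with any $2D$-bounded $h$, so $|g\cdot h|\le N^{20}$.

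The cap consists of $M$ copies of
$$M-g\cdot(v-v^0)\ge0.$$
Its slack is at least $M/2$ on the feasible region. It contributes exactly $-g$ to $\sum_i u_ia_i$ at $v^0$. Hence $v^0$ is the analytic center.

All data have polynomial bit size. All normals have entries at most $2^{O(n^4)}$; for $g$, note that the terms of the gate walls cancel. Outside the $p$-coordinates the entries are at most $2^{O(n)}$. All slacks are at most $2^{O(n)}$, so (5) gives
$$|\tau y_i|\le2^{O(n)}u_i^2. \tag{8}$$

### The invariant

Let $E_k$ be the energy of the $2N$ pieces of gate $k$, and $W_k$ that of its walls. Let $E_*$ be the energy of the clock, and $u_q=1/(N-q)$. Condition $\mathrm I(S)$ states that $S\ge\sqrt G$ and, for all $k$,
$$S/2\le E_*\le2^nS,\qquad\Gamma S\le E_k,\qquad E_k+W_k\le K_kS/\Gamma,\qquad u_q\ge G^2\Gamma S.$$

## 5. Leaving the center

While $z_0\ge D$, the objective is at least $D$. So we may assume that some iterate has $z_0<D$.

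**Lemma 7.** The first iterate with $z_0<D$ has $z_0>2$ and satisfies $\mathrm I(S)$ for some $S$.

*Proof.* We work in the coordinates $(z_0,q,\zeta,p)$. In them $c_{z_0}\sim1$, $c_q=-G^2$, $c_{\zeta_k}\in[\varepsilon_k,2\varepsilon_k]$, $c_{\zeta_*}=\varepsilon_*$ and $c_p=0$. Let $E$ be the energy of the starter's pieces. A subscript on $\|\cdot\|$ restricts the defining sum to a group of constraints.

**Step 1: $E$ reaches $G$.** Consider the initial run of steps that start with $E<G$ and $q\le N-\frac12$. Initially $E\ge N^6$. Assume inductively that $E\ge N^6/2$ and $q\ge\frac12$.

Then all slacks of the starter are at most $N^2$. So $z_0\ge D$, and every $h$ with $\|h\|_{\mathcal A\cup\mathcal B}\le1$ is $N^2$-bounded. By (7) and the choice of $M$, every $N^2$-bounded $h$ has $\|h\|_{\mathcal C}\le N^{-6}$. Hence
$$\|\Delta v\|_{\mathcal C}\le N^{-6}|\delta|_2,\qquad\|c\|_*\le2G^2N^2.$$
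By Cauchy–Schwarz, the $z_0$- and $q$-components of the force of $\mathcal C$ are at most $N^{-12}\|c\|_*$. Since all forces sum to $c$, the starter has $F\sim G^2$ and $|\ell|\le G^2/N^3$. It is therefore pushed upwards. Lemma 6(a) continues the induction and gives $\tau=O(NE/G^2)$.

Pair $H\Delta v=-\tau c$ with the $(\zeta,p)$-part of $\Delta v$. This gives
$$\|\Delta v\|_{\mathcal B}\le\tau+N^{-12}|\delta|_2.$$
The term in (6) containing $\ell^2$ is $O(N^{-3})$. So (1) forces the starter's share to be at least $1/(2n)$.

If the run ends with $q>N-\frac12$, Lemma 6(b) gives $E\ge G$. Thus in either case it ends with $E\ge G$, and still $z_0\ge D$.

**Step 2: the gates charge while $E$ drains.** Let $t$ be the time of all steps up to the first iterate with $z_0<D$. Monotonicity of the objective gives $q\ge\frac14$. By (7) and (8), the constraints of $\mathcal C$ and the starter's left wall have impulses of size at most $2^{O(n)}$.

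The same holds for the ceilings. If a ceiling has slack at most $1$, the pieces of $\mathcal B$ in the same variable $\zeta$ have slack at least $2$. That component of $\sum_i y_ia_i=c$ then gives $\tau y_{\rm ceiling}\le2^{O(n)}$. If the slack exceeds $1$, (8) gives the same inequality. By (5), $u_{\rm ceiling}\le2^{O(n)}$ throughout, and (8) applies.

Now read off the components of $\sum_i y_ia_i=c$ and sum (5).

* *Component $z_0$.* In each step $E$ drops by at most $2\tau+2^{O(n)}$. At the end $E<1$, since every piece has slack at least $D-N^2$. Hence $t\ge G/3$.
* *Component $q$.* At the end $NE+u_q\ge G^2t-2^{O(n)}$, so $u_q\ge G^2t/2$.
* *Components $\zeta$.* At the end $E_k\ge\varepsilon_kt/2$ and $\varepsilon_*t/2\le E_*\le O(\varepsilon_*t)$.
* *Components $p$.* Each $+$ branch has $\tau|F|\le2^{O(n^4)}$. With Lemma 3 this gives $E_k+W_k=O(Nt)$.

These bounds give $\mathrm I(\varepsilon_*t)$. Finally, (1) applied to the floor gives $z_0\ge(1-\lambda)D>2$. ∎

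## 6. Motion along the path

We return to the original coordinates. Let $\gamma(x)$ be the piecewise linear curve
$$z_0=x,\quad z_k=|2z_{k-1}-1|,\quad r=\max_j\big(jz_n-j(j+1)/10\big),\quad p=0,\quad q=N.$$
It is feasible for $0\le x\le D+1$. The objective $\psi(x)$ along it has slope $\sim1$, with $\psi(x)\ge x$ and $\psi(0)=o(1)$.

The *position* of an iterate is the $x$ for which $\psi(x)$ equals its objective value. Positions decrease strictly.

The *kinks* of $\gamma$ are the multiples of $2^{-n}/5$ in $(0,1)$.

* At a multiple of $2^{-n}$, exactly one $d_k$ changes sign, and $z_n\in\{0,1\}$. We call this a *flip* of gate $k$.
* At every other kink the maximizing clock piece changes. Four consecutive clock kinks form a *tick*.

As $x$ decreases from above $1$, ticks and flips alternate, starting with a tick.

On each linear segment of $\gamma$, one branch of each gate and one clock piece are *active*. We also call the gate walls and the starter's right wall active. At each kink, one branch or clock piece *leaves* and another *enters*.

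Call an iterate *close* if $E_*$ and all $E_k$ are at least $\eta^{-2}$, and $u_q\ge G^2/\eta$. Then each gate and the clock have a piece of slack at most $2N\eta^2$. It follows that a close iterate at position $x$ is within $\eta^{1/2}$ of $\gamma(x)$.

In this section all steps start at close iterates with $\frac12\le x\le D+1$. The *stay* at a kink consists of the steps that start within $\xi$ of it. All other steps are *travel steps*.

**No stay is skipped.** By (1), the nearly tight pieces of a close iterate had slack $O(N\eta^2)$ one step earlier. These pieces fix a branch of every gate and a clock piece. So two consecutive close iterates have positions within $o(\xi)$ of one common closed segment. Hence every kink that is passed has a nonempty stay.

Moreover, entering constraints have $u=O(1/\xi)$ when the stay begins, by (1). Leaving constraints have $u=O(1/\xi)$ when it has ended.

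### Travel steps are negligible

In a travel step, inactive constraints have slack at least $\xi/2$. The direction $\gamma'$ leaves all active slacks unchanged. So $\|\gamma'\|\le2^{O(n)}/\xi$, and therefore $\|c\|_*\ge2^{-O(n)}\xi$. The objective falls by $\tau\|c\|_*^2\le3D$, so $\tau\le\xi^{-3}$.

By (8), inactive impulses are at most $2^{O(n)}\xi^{-2}$. Solve the components $r,z_n,\dots,z_1,p$ of $\sum_i y_ia_i=c$ in this order and apply Lemma 3. All impulses in the gates and the clock are then at most $\xi^{-4}$.

So all travel steps together change the energy of any set of these constraints by at most $1/\eta$. By the $q$-component, they decrease $u_q$ by at most $1/\eta$. These amounts are negligible against $S\ge\sqrt G$, and the estimates below absorb them.

### Forces in a stay

Call a constraint *near* if it is active on either side of the kink, and *far* otherwise. Near slacks are at most $2^{O(n)}\xi$. Far slacks are at least $2^{-O(n)}$.

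Let $\|h\|\le1$. The walls give $|h_{p_k}|\le N\eta$ and $G^2|h_q|\le\eta$. Subtracting a leaving constraint from an entering one bounds one $z$-coordinate of $h$ by $2^{O(n)}\xi$. The other near constraints propagate this bound to all the $z_k$ and to $r$.

Consequently $\|c\|_*\le2^{O(n)}\xi$, and $\|a_i\|_*\le2^{O(n)}\xi$ for every far $i$. So the far constraints contribute at most $\xi|\delta|_2^2$ to $|\delta|_2^2$, and their force has entries at most $\xi^{1/2}$.

Let $\ell_k=\sum y$ and $\beta_k=\sum\sigma y$, summed over the near pieces of gate $k$. Let $-F_k$ be the $p_k$-component of the force of its near constraints. Let $y^*_j$ denote the multipliers of the near clock pieces. Up to errors of $\xi^{1/2}$, the equation $\sum_i y_ia_i=c$ reads
$$-2\beta_1=1,\qquad\ell_k-2\beta_{k+1}=\varepsilon_k\ \ (k<n),\qquad\ell_n-\sum_jjy_j^*=\varepsilon_n,$$
$$\sum_jy_j^*=\varepsilon_*,\qquad F_k=-K_k\sum_j\chi_jy_j^*,\qquad y_q=G^2.$$
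In particular, $u_q$ increases.

A gate that is not flipping has $\beta_k=\pm\ell_k$. Pairing $c$ with the direction of the outgoing segment shows that the leaving multipliers have negative sum. We obtain the following.

* **At a clock kink:** $|\ell_k|\sim2^{-k}$, $y^*_{\rm enter}\sim2^{-n}$, $y^*_{\rm leave}\sim-2^{-n}$, and
$$F_k\sim2^{-n}K_k(\chi_{\rm leave}-\chi_{\rm enter}).$$
* **At a flip of gate $j$:** $|\ell_k|\sim2^{-k}$ for $k<j$, $|\beta_j|\sim2^{-j}$, and $\ell_k\in[\varepsilon_k/2,2\varepsilon_k]$ for $k\ge j$. The single near clock piece has $y^*\sim\varepsilon_*$ and $\chi=0$, so $|F_k|\le\xi^{1/2}$. By Lemma 3, all gate multipliers have size at most $2^{O(n)}$.

In both cases every entering constraint has $y_i\le2^{O(n)}$, and in each step one of them has $y_i\ge2^{-O(n)}$. Since $\tau y_i\le\lambda u_i$, (5) gives
$$\tau\le2^{O(n)}\big(1/\xi+\text{time elapsed in the stay}\big). \tag{9}$$

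**Lemma 8.** Let $E$ be the value, at the start of a stay, of $E_*$ for a clock kink or of $E_j$ for a flip of gate $j$. Suppose $E\ge\eta^{-4}$. Then every initial part of the stay has time at most $2^{O(n^2)}E$. A completed stay has time at least $2^{-O(n)}E$.

*Proof.* In a completed stay, the energy of the leaving constraints falls from at least $E/2$ to $O(N/\xi)$. It falls by at most $2^{O(n)}\tau$ per step. This gives the lower bound.

*Upper bound at a clock kink.* Put $X=s_{\rm leave}-s_{\rm enter}$ and $w^2=s_{\rm leave}^2+s_{\rm enter}^2$. Then
$$\Delta X\sim2^{-n}\tau w^2,\qquad\delta_{\rm leave}^2+\delta_{\rm enter}^2\sim(2^{-n}\tau w)^2. \tag{10}$$
Since $s_{\rm leave}$ increases, $w\ge\max(|X|,1/E)$. Apply Lemma 5 with (9).

*Upper bound at a flip.* Put $X=-\sigma_{\rm leave}d_j$ and use the coordinates $(z_j,X,p_j)$ for the gate. Its force is $(\ell_j,-|\beta_j|,-F_j)$. Let $H_j$ be its $3\times3$ Hessian, and put $w^2=(H_j^{-1})_{XX}$.

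The $X$-column of $H_j^{-1}$, divided by $w^2$, is the least-norm direction with $X$-component $1$. By Lemma 3 its entries are $O(N)$. Hence $\Delta X\sim2^{-j}\tau w^2$.

Let $s_{\rm leave}$ and $s_{\rm enter}$ be the least slacks among the pieces of the two branches. They differ by $2|X|$. Test the two directions that fix $p_j$ and the slacks of one branch. This gives
$$w^2\ge\frac{\max(s_{\rm leave},s_{\rm enter})^2}{4N}\ge\frac{\max(|X|,1/U)^2}{4N},$$
where $U$ is the current energy of the leaving pieces.

It remains to bound $U$. Consider the constraints of the gate that meet at the breakpoint nearest to $p_j$. They are either two pieces from each branch, or one piece from each branch and a wall. All other constraints of the gate have slack at least $\eta/2$, so their impulses are at most $2^{O(n)}\eta^{-2}$.

Every basis of these three or four constraints contains the leaving and the entering copy of some piece. So for the force $(0,-|\beta_j|,0)$, every basic solution is supported on such a pair and is nonpositive on the leaving branch. Lemma 3 and linearity now give
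$$\tau y_i\le O(N)\,(\varepsilon_j\tau+\eta^{-3})$$
for every leaving piece.

By (5), $U\le2E$ as long as the elapsed time is at most $\Gamma E$. By Lemma 5, the steps that start in this period have total time at most $2^{O(n^2)}E<\Gamma E$. So they make up the whole stay. ∎

## 7. The invariant is preserved

**Lemma 9.** Suppose $\mathrm I(S)$ holds before a tick. Then all iterates remain close through this tick and the following flip. After that flip, $\mathrm I(S')$ holds for some $S'\ge S$.

*Proof.* The upper bounds of Lemma 8 hold for initial parts of stays. So the energy bounds below establish closeness one step at a time.

**The tick.** In each of the four stays, the energy of the near clock pieces does not decrease, and $E_*$ grows by a factor of at most $2^{O(n^2)}$. So each stay has time between $2^{-O(n)}S$ and $2^{O(n^2)}S$.

Since $|\ell_k|\le1$, the energy $E_k$ loses at most $2^{O(n^2)}S$ over any part of the tick. Thus $E_k\ge\Gamma S/2$ throughout, and the iterates stay close. The multipliers of gate $k$ are $O(\Gamma K_k)$, so at the end of the tick
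$$E_k+W_k\le\Gamma^2K_kS. \tag{11}$$

*Claim: each $E_k$ reaches $K_kS/\Gamma$ during the tick.*

Suppose this fails for some $k$. In the first stay, $\chi$ changes from $0$ to $1$. So the active branch of gate $k$ is pushed downwards with strength $\Phi_1=2^{-n}K_k$. We bound the time of two kinds of steps.

* Steps that start within $\eta/2$ of the right wall have total time at most $2^{O(n^2)}S/\Gamma$. This is Lemma 5 with $X=N\eta-p_k$, $U=2K_kS/\Gamma$ and $\kappa=\Phi_1/18$, using (9).
* Steps that start in $[\eta/2,N\eta-\eta/2]$ have total time at most $2^{O(n)}S/\Gamma$. This is Lemma 6(a), with the assumed bound on $E_k$.

The stay is longer than these two times together, so it ends with $p_k<\eta/2$. Piece $0$ then has $u\ge\Gamma S/(3N)$, and travel steps change this negligibly. So the second stay begins with $p_k\le2\eta$. At that point $W_k\le2^{O(n^2)}K_kS$, by (5).

In the second stay, $\chi$ changes from $1$ to $-\Gamma$. The slider is pushed upwards with strength $\Phi_2=(\Gamma+1)\Phi_1$. Since $W_k/\Phi_2\le2^{O(n^2)}S/\Gamma$ at its start, the same two time bounds hold, now with the left wall. As in Lemma 6, $p_k$ moves by less than $2\eta$ per step. Hence the stay contains a run that takes $p_k$ from $[\eta/2,3\eta]$ to beyond $N\eta-\eta/2$.

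We check the remaining hypothesis of Lemma 6(b). There are $n+1$ movers: the $n$ active branches and, by (10), the clock quantity $X$ with the single breakpoint $0$. Besides their shares, $|\delta|_2$ has three kinds of contributions:

* the terms in (6) containing $\ell^2$, each with square root at most $O(\tau\sqrt N/(\Gamma S))\le2^{O(n^2)}/\Gamma$;
* the starter's right wall, with $\delta\le2\tau G^2/u_q\le2^{O(n^2)}/\Gamma$;
* the far constraints, which contribute at most $\xi^{1/2}|\delta|_2$.

Since $|\delta|_2\ge1/n$, in every step some mover has share at least $n^{-3/2}/2$. Lemma 6(b) gives $E_k\ge G\Gamma S/3>K_kS$. This contradiction proves the claim.

Later losses in the tick are at most $2^{O(n^2)}S$. So at the end of the tick
$$E_k\ge K_kS/(2\Gamma)\qquad\text{for all }k. \tag{12}$$

**The flip.** Suppose gate $j$ flips, and let $T$ be the time of the stay. By (11), (12) and Lemma 8,
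$$K_jS/\Gamma^2\le T\le\Gamma^3K_jS.$$
Put $S'=\varepsilon_*T$, so that $S'\ge\Gamma^5S$. We apply (5) to the forces at a flip.

* For $k<j$ we have $K_k\ge\Gamma^{11}K_j$ and $|\ell_k|\le1$. So $E_k\ge K_kS/(3\Gamma)-T\ge T\ge\Gamma S'$ throughout the stay.
* For $k\ge j$, the energy of the near pieces increases. At the end, $E_k\ge\varepsilon_kT/2\ge\Gamma S'$.
* The energy of the near clock piece increases. At the end, $S'/2\le E_*\le2^{O(n^2)}S+O(S')\le2^nS'$.
* For all $k$, $E_k+W_k\le2\Gamma^2K_kS+2^{O(n)}T\le K_kS'/\Gamma$.
* At the end, $u_q\ge G^2T/2\ge G^2\Gamma S'$.

So the iterates stay close and $\mathrm I(S')$ holds. The invariant has explicit constants, so the implied constants do not accumulate from one tick to the next. ∎

**Proof of Theorem 1.** The optimum is at most $\psi(0)=o(1)$. If $z_0\ge D$ at all the iterates considered, we are done.

Otherwise, Lemma 7 gives a close iterate at a position greater than $1$ that satisfies the invariant. By Lemma 9, the iterates stay close as long as the position is at least $1/2$. No stay is skipped, so each kink that is passed uses at least one step.

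The kinks are $2^{-n}/5$ apart. After $2^n$ steps the position is therefore at least $3/4$. The objective is then at least $3/4$, and the gap is at least $1/2$. ∎
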